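\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\loc}{\mathrm{loc}}

\title[Approximating pseudo-rotations with the same angle]
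{Approximating continuous pseudo-rotations by conjugates of the rotation with the same angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every area preserving irrational pseudo-rotation of the closed disk, the closed annulus or the sphere is a uniform limit of smooth conjugates of the rigid rotation with the same angle. The map is only assumed to be a homeomorphism, and the angle is an arbitrary irrational number. This strengthens Bramham's periodic approximation theorem and answers a question of B\'eguin, Crovisier and Le Roux. The proof combines the Floer equation with distortion estimates for univalent maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main result}
This paper answers the following question for area preserving maps.

\begin{quote}
\textit{Does an irrational pseudo-rotation always lie in the closure of the conjugacy class of the rigid rotation with the same angle?}
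\end{quote}

It was raised by B\'eguin, Crovisier, Le Roux and Patou \cite{BCLP} for the closed annulus, and by B\'eguin, Crovisier and Le Roux \cite{BCL} for area preserving homeomorphisms of the open annulus, or equivalently of the sphere. It is closely related to Katok's problem of approximating zero entropy systems by integrable ones. That problem led Bramham \cite{Br} to prove that every $C^\infty$ irrational pseudo-rotation of the disk is a uniform limit of periodic diffeomorphisms.

Let $M$ be the closed disk, the closed annulus or the $2$-sphere, and let $R_\alpha$, $\alpha\in\R/\Z$, be the rigid rotation of $M$ through $2\pi\alpha$. The center of the disk and the two points of the sphere on the axis of rotation will be called \emph{poles}. Let $\Homeo_*(M)$ be the group of orientation preserving homeomorphisms that fix each pole and preserve each boundary circle. An \emph{irrational pseudo-rotation} is an area preserving element of $\Homeo_*(M)$ with no periodic points other than the poles. It has an irrational \emph{angle} $\alpha\in\R/\Z$; see section \ref{S:pseudo}.

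\begin{theorem}[Main result]\label{T:main}
Let $f$ be an irrational pseudo-rotation of $M$ with angle $\alpha$. Then there are $C^\infty$-diffeomorphisms $h_k\in\Homeo_*(M)$ such that $h_kR_\alpha h_k^{-1}\to f$ uniformly.
\end{theorem}

This goes beyond \cite{Br} in three ways. The map $f$ need not be differentiable, the approximating maps have exactly the angle of $f$, and the annulus and the sphere are included. The second point is new for $C^\infty$ maps as well; as far as we know it had not been established for any Diophantine angle.

The converse is known. It is an observation of Le Calvez, recorded for the disk in \cite{Br}. We prove it in appendix \ref{A:converse}, because the underlying lemma is needed for theorem \ref{T:main}.

\begin{proposition}\label{P:converse}
Let $\alpha$ be irrational. If an area preserving $f\in\Homeo_*(M)$ is a uniform limit of maps $h_kR_\alpha h_k^{-1}$ with $h_k\in\Homeo_*(M)$, then $f$ is an irrational pseudo-rotation with angle $\alpha$.
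\end{proposition}

So the area preserving maps in the closure of the conjugacy class of $R_\alpha$ are exactly the pseudo-rotations of angle $\alpha$. We also obtain the following.

\begin{corollary}\label{C:main}
Every irrational pseudo-rotation $f$ of $M$ is a uniform limit of periodic $C^\infty$-diffeomorphisms. If $M$ is the annulus or the sphere and $f$ has angle $\alpha$, then the conjugacy classes of $f$ and of $R_\alpha$ in $\Homeo(M)$ have the same closure.
\end{corollary}

Some recurrence assumption is necessary in theorem \ref{T:main}. The map $(x,y)\mapsto(x+\alpha,y^2)$ of $\R/\Z\times[0,1]$ has rotation set $\{\alpha\}$, but it moves an essential circle off itself, which no limit of conjugates of rotations does. Our proof works whenever $f$ preserves a finite measure of full support. As in \cite{Br}, we do not show that the maps $h_k$ can be chosen area preserving.

\subsection{Idea of the proof}
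We work on the cylinder $\C/\Z$. Approximate $f$ by a smooth conservative map $\psi$, the time-one map of a vector field $X(t,\cdot)$, and choose a rational $\beta=p/q$ below all rotation numbers of $\psi$. The solutions of
\[
 u_s+i\big(u_t-X(t,u)\big)=0,\qquad u(s,t+q)=u(s,t)+p
\]
form a foliation, and $g:u(0,0)\mapsto u(0,1)$ is a periodic map. This way of producing periodic maps is Bramham's \cite{Br}. In our setting the foliation can be built from Schauder's fixed point theorem and Liouville's theorem. Two further ideas are needed.

The first concerns the estimate of $g-f$. In \cite{Br,LC} it comes from a small energy, and depends on the derivatives of the map. Here those derivatives blow up as $\psi\to f$. We use instead that the trajectories of $X$ cross the leaves in only one direction. If $X$ is concentrated in short time intervals, then $u$ is a univalent holomorphic map between these intervals, and the points of its image can only return with rotation greater than $\beta$. Under $f$ every disk has returns with rotation less than $\alpha$. So for $\beta$ near $\alpha$ the image contains no disk of definite size. Koebe's theorem and a length-area argument then bound $g-f$, using only the modulus of continuity of $f$.

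The second concerns the angle. Keeping $\psi$ fixed, we let $p/q$ tend to an irrational $\beta$, and show that the limit of the maps $g$ is approximated by conjugates of $R_\beta$. This requires $\beta$ to lie outside the rotation set of $\psi$, which at first excludes $\beta=\alpha$. However, the estimate does not require $\psi$ to preserve the same measure as $f$. We can therefore run the construction twice. The first run gives conjugates of $R_\beta$ near $f$ with $\beta\neq\alpha$, and these serve as $\psi$ in a second run with angle $\alpha$.

\subsection{Related results in the literature}
Le Calvez \cite{LC} gave a finite dimensional proof of Bramham's theorem, valid for $C^1$ pseudo-rotations of the disk whose boundary map is $C^1$-conjugate to a rotation. Foliations transverse to the dynamics are central there, and in his earlier approximation theorem on the torus \cite{LC04}. The idea of bounding displacement through the returns of small disks appears in the rigidity theorem of Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ}.

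The closest result with a prescribed angle is due to Bramham and Zhang \cite{BZ}. For a Baire generic set of Liouville numbers $\alpha$, every $C^\infty$ pseudo-rotation of the annulus with angle $\alpha$ is a $C^\infty$-limit of area preserving conjugates of $R_\alpha$. They report that Avila and Krikorian have announced the same for all non-Brjuno $\alpha$. These conclusions are stronger than ours for the maps they cover, which form a class of smooth maps with angles in a set of measure zero. The argument of \cite{BZ} uses iterates of $f$ that are close to the identity. In low regularity such iterates need not exist \cite{AFLXZ,LWY}.

The opposite approximation, of $R_\alpha$ by conjugates of $f$, is proved in \cite{BCLP} for the closed annulus and in \cite{BCL} for the sphere.

\section{Irrational pseudo-rotations}\label{S:pseudo}

Let $\A=\C/\Z$, with coordinate $z=x+iy$ and the Euclidean metric. Let $\cH$ be the group of orientation preserving homeomorphisms of $\C$ that commute with $z\mapsto z+1$. An element of $\cH$ induces a homeomorphism of $\A$ fixing both ends, which we denote by the same letter. For $\beta\in\R$ we call $R_\beta(z)=z+\beta$ a rotation. Let $\cD\subset\cH$ be the group of smooth diffeomorphisms that agree with a rotation near each end, and put
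\[
 \cC_\beta=\{hR_\beta h^{-1}\mid h\in\cD\}\subset\cD .
\]
Fix a smooth area form $\omega=a(y)\,dx\wedge dy$ on $\A$ of total area $1$. We write $D(z,r)$ for the open disk with center $z$ and radius $r$.

We use two classical facts about a compact connected surface.
\begin{itemize}
\item Consider two Borel measures of the same finite mass that have no atoms, are positive on open sets and vanish on the boundary. Then one is carried to the other by a homeomorphism fixing the boundary pointwise (Oxtoby--Ulam \cite{OU}).
\item Every homeomorphism is a uniform limit of diffeomorphisms. If it is the identity near the boundary, they can be chosen so too \cite{Mu}. If in addition it preserves a smooth area form, they can be chosen to preserve that form \cite{Oh,Si}.
\end{itemize}

A point $z$ that is recurrent in $\A$ for $f\in\cH$ has \emph{rotation number} $\rho$ if $l_j/n_j\to\rho$ whenever $f^{n_j}(z)-l_j\to z$ with $n_j,l_j\in\Z$ and $|n_j|\to\infty$. The next statement combines the characterization of pseudo-rotations and the line translation theorem of \cite{BCL}; the first part rests on work of Franks and Le Calvez.

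\begin{theorem}[B\'eguin--Crovisier--Le Roux]\label{T:BCL}
Suppose $f\in\cH$ preserves $\omega$ and has no periodic point in $\A$. Then the set of rotation numbers of its recurrent points consists of one irrational number $\alpha$. For every $m$ there is a properly embedded line $\gamma\subset\A$ joining the two ends such that $\gamma,f(\gamma),\dots,f^m(\gamma)$ are pairwise disjoint and have the same cyclic order as the iterates of a vertical line under $R_\alpha$.
\end{theorem}

We call $\alpha$ the \emph{angle} of $f$. The angle of a pseudo-rotation of $M$ is defined, modulo $1$, by removing the poles and the boundary and identifying what remains with $\A$. The following consequence of theorem \ref{T:BCL} is proved in appendix \ref{A:top}.

\begin{lemma}\label{L:coordinates}
For $f$ as in theorem \ref{T:BCL} and $\eta>0$, there is an $\omega$-preserving $\Phi\in\cH$ with $|\re(\Phi f\Phi^{-1}(z)-z)-\alpha|<\eta$ for all $z\in\C$.
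\end{lemma}

To treat poles and boundary circles together we make a definition.

\begin{definition}
A \emph{normalized pseudo-rotation} is a map $f$ as in theorem \ref{T:BCL}, together with a labeling of each end of $\A$ as \emph{flat} or \emph{polar}. We require $f=R_\alpha$ on $\{y\geq1\}$ if the upper end is flat, and on $\{y\leq-1\}$ if the lower end is flat. A \emph{band} is a set $\{y_0\leq y\leq y_1\}\subset\C$, where $y_0=-\infty$ or $y_1=+\infty$ is allowed only if the corresponding end is flat. We say that $f_j\to f$ \emph{on bands} if the convergence is uniform on every band.
\end{definition}

A normalized pseudo-rotation maps bands into bands and is uniformly continuous on each of them. The next lemma is a version of Atkinson's recurrence argument \cite{At}.

\begin{lemma}\label{L:returns}
Let $f$ be normalized with angle $\alpha$, let $\psi_j\in\cH$ converge to $f$ on bands, let $B$ be a band and $r>0$. There are $j_0$ and $\eta>0$ with the following property. If $j\geq j_0$ and $|\beta-\alpha|<\eta$, then every disk of radius $r$ centered in $B$ contains two points $z$ and $\psi_j^n(z)-l$, where $n\geq1$ and $l<n\beta$ are integers.
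\end{lemma}
\begin{proof}
Let $D$ be an open disk of diameter less than $1$. For almost every $z\in D$ define the first return by $f^{n(z)}(z)-l(z)\in D$. The function $n$ is integrable. Suppose that $l-n\alpha>0$ almost everywhere. By Birkhoff's theorem for the return map, the ratio of the Birkhoff sums of $l-n\alpha$ and of $n$ converges almost everywhere to a limit in $(0,\infty]$. But lemma \ref{L:coordinates} shows that this ratio tends to $0$, since each $\Phi-\id$ is bounded on $D$. As $\alpha$ is irrational, it follows that $D$ has a return with $l<n\alpha$.

Such a return persists when $f$ and $\alpha$ are perturbed. By compactness, finitely many disks $D$ therefore suffice for all centers in a compact part of $\A$. For a center $z$ with $|y|\geq2$ in a flat end, use $z$ itself and one fixed pair $(n,l)$ with $0<n\alpha-l<r/2$.
\end{proof}

\begin{definition}
A map $\psi\in\cD$ is \emph{admissible} if it preserves a smooth area form on $\A$ that equals $\omega$ near the ends. Its \emph{lower rotation number} is
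\[
 \rho(\psi)=\lim_{n\to\infty}\frac1n\inf_{z}\re(\psi^n(z)-z)=\sup_{n\geq1}\frac1n\inf_{z}\re(\psi^n(z)-z).
\]
\end{definition}

The two expressions agree by superadditivity. Every $\psi=hR_\beta h^{-1}\in\cC_\beta$ is admissible, since it preserves $h_*\omega$, and has $\rho(\psi)=\beta$. The following is also proved in appendix \ref{A:top}.

\begin{lemma}\label{L:smoothing}
Let $f$ be normalized with angle $\alpha$ and let $\beta<\alpha$. Then $f$ is the limit on bands of admissible maps $\psi_j$ with $\rho(\psi_j)>\beta$.
\end{lemma}

\section{Foliations by solutions of the Floer equation}\label{S:foliations}

Let $\psi$ be admissible, and let $\rho_+,\rho_-\geq\rho(\psi)$ be the angles of the rotations with which it agrees near the upper and lower ends. After composition with a twist $z\mapsto z+\chi(y)$ it becomes the identity of $\C$ near both ends. So by Smale's theorem \cite{Sm} there is a smooth path in $\cD$ from $\id$ to $\psi$, whose members are rotations on $\{y\geq Y_0\}$ and on $\{y\leq -Y_0\}$ for a fixed $Y_0$. Let $K_0\geq1$ bound the dilatation $\|L\|^2/\det L$ of all differentials $L$ of the inverses of these maps.

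We run through this path quickly. Put $\tau=1/(4K_0)$, and parameterize the path as a smooth isotopy $\phi_t$ with
\[
 \phi_t=\id\ \text{ for }0\leq t\leq\tfrac12-\tau,\qquad \phi_t=\psi\ \text{ for }\tfrac12\leq t\leq1 .
\]
Extend it to $t\in\R$ by $\phi_{t+1}=\phi_t\psi$. Its generating vector field $X:\R\times\C\to\C$ is $1$-periodic in $t$ and in $x$, and is bounded with all derivatives. It vanishes unless $t\in(\frac12-\tau,\frac12)+\Z$. For $\pm y\geq Y_0$ it equals a real function $r_\pm(t)$ with $\int_0^1r_\pm=\rho_\pm$. We fix such an isotopy for each admissible map.

For a rational $\beta=p/q<\rho(\psi)$, let $\cM$ be the set of smooth maps $u:\R^2\to\C$ with bounded gradient that satisfy
\begin{equation}\label{E:floer}
 u_s+i\big(u_t-X(t,u)\big)=0,\qquad u(s,t+q)=u(s,t)+p .
\end{equation}
It is invariant under $u\mapsto u+1$, under real translations in $s$, and under integer translations in $t$. We write $\zeta=s+it$ and $\lambda_\pm=\rho_\pm-\beta>0$. To $u\in\cM$ we associate
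\[
 w(s,t)=\phi_t^{-1}(u(s,t)).
\]
Since $u_t-X=iu_s$, we have
\begin{equation}\label{E:w}
 w_s=D\phi_t^{-1}(u_s),\qquad w_t=D\phi_t^{-1}(iu_s).
\end{equation}

\begin{theorem}\label{T:foliation}
The set $\cM$ has the following properties.
\begin{itemize}
\item \textbf{Foliation:} For each $z\in\C$ there is exactly one $u_z\in\cM$ with $u_z(0,0)=z$. It depends continuously on $z$, and its gradient is bounded independently of $z$. The functions $\partial_su_z$, and $u_z-u_{z'}$ for $z\neq z'$, vanish nowhere.
\item \textbf{Linearization:} Put $g(z)=u_z(0,1)$ and $\sigma^s(z)=u_z(s,0)$. There is $c\in\cH$ with $c(g(z))=c(z)+\beta$ and $c(\sigma^s(z))=c(z)+i\lambda_-s$.
\item \textbf{One-sided returns:} For $u\in\cM$ the map $w$ is injective. Let $I$ be an open interval of length at most $1$. If $z$ and $\psi^n(z)-l$ both lie in $w(\R\times I)$, where $n\geq1$ and $l$ are integers, then $l>n\beta$.
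\end{itemize}
\end{theorem}

This is proved in section \ref{S:construction}. We call $g=g_{\psi,\beta}$ the \emph{periodic map} of $(\psi,\beta)$. The next two propositions are proved in sections \ref{S:estimate} and \ref{S:compactness}.

\begin{proposition}\label{P:estimate}
Let $f$ be normalized with angle $\alpha$, and let $\psi_j$ be admissible maps converging to $f$ on bands. For every band $B$ and $\epsilon>0$ there are $j_0$ and $\eta>0$ such that $|g_{\psi_j,\beta}-f|\leq\epsilon$ on $B$, for all $j\geq j_0$ and all rationals $\beta<\rho(\psi_j)$ with $|\beta-\alpha|<\eta$.
\end{proposition}

\begin{proposition}\label{P:limit}
Let $\psi$ be admissible, and let $\beta_k<\rho(\psi)$ be rationals converging to an irrational $\beta<\rho(\psi)$. Then a subsequence of $g_{\psi,\beta_k}$ converges locally uniformly to a map that is a uniform limit, on all of $\C$, of elements of $\cC_\beta$.
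\end{proposition}

\section{Proof of theorem \ref{T:main}}

We first prove the theorem on the cylinder.

\begin{theorem}\label{T:cylinder}
A normalized pseudo-rotation $f$ with angle $\alpha$ is the limit on bands of elements of $\cC_\alpha$.
\end{theorem}
\begin{proof}
Propositions \ref{P:estimate} and \ref{P:limit} together give the following statement, for any normalized $f$ with angle $\alpha$.
\begin{itemize}
\item[$(*)$] If $\psi_j\to f$ on bands with $\psi_j$ admissible, and $\beta_j<\rho(\psi_j)$ are irrationals converging to $\alpha$, then there are $g_j\in\cC_{\beta_j}$ with $g_j\to f$ on bands.
\end{itemize}
Choose irrationals $\beta_j<\alpha$ converging to $\alpha$. Lemma \ref{L:smoothing} provides admissible $\psi_j\to f$ with $\rho(\psi_j)>\beta_j$. So $(*)$ gives $g_j\in\cC_{\beta_j}$ converging to $f$ on bands.

Now conjugate by the reflection $z\mapsto-\bar z$, and denote this operation by a prime. Then $f'$ is normalized with angle $-\alpha$. The maps $g_j'\in\cC_{-\beta_j}$ are admissible, converge to $f'$ on bands, and satisfy $\rho(g_j')=-\beta_j>-\alpha$. Apply $(*)$ to $f'$, the maps $g_j'$ and the constant sequence $-\alpha$. We obtain elements of $\cC_{-\alpha}$ converging to $f'$ on bands. Reflecting back finishes the proof.
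\end{proof}

Boundary circles are turned into flat ends by the next lemma.

\begin{lemma}\label{L:circle}
Let $G_0$ be an orientation preserving circle homeomorphism with irrational rotation number $\alpha$. There is a continuous path of orientation preserving circle homeomorphisms $\xi_r$, $0<r\leq1$, such that $G_r=\xi_rR_\alpha\xi_r^{-1}\to G_0$ as $r\to0$.
\end{lemma}
\begin{proof}
Work with lifts. Let $F_0=G_0$, and for $r>0$ let $F_r$ be the convolution of $G_0$ with a Gaussian of width $r$, which is a smooth diffeomorphism. The rotation number of $F_r+b$ is continuous in $(r,b)$, and as a function of $b$ takes each irrational value exactly once \cite[\S11.1]{KH}. So there is a continuous $b(r)$ with $b(0)=0$ such that $G_r=F_r+b(r)$ has rotation number $\alpha$. For $r>0$, Denjoy's theorem shows that $G_r$ is conjugate to $R_\alpha$, and we can take for $\xi_r^{-1}$ the distribution function of its invariant probability measure. This measure is unique, hence depends continuously on $r$.
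\end{proof}

\begin{proof}[Proof of theorem \ref{T:main}]
Every element of $\Homeo_*(M)$ is a uniform limit of diffeomorphisms in $\Homeo_*(M)$. So it suffices to approximate $f$ by topological conjugates of $R_\alpha$. The set of maps that can be approximated in this way is closed and invariant under conjugation.

For each boundary circle $S$ apply lemma \ref{L:circle} to $G_0=f|_S$, which has no periodic points. Attach a collar $S\times[0,\delta]$ to $M$ along $S\times\{0\}$, and extend $f$ by $(x,r)\mapsto(G_r(x),r)$. This gives a homeomorphism $f_\delta$ of a surface $M_\delta$, with no periodic points except the poles. On $S\times(0,\delta]$ it is conjugate to a rotation. In particular $f_\delta$ preserves a finite measure of full support without atoms, and we may choose the mass of each half of a collar freely.

Identify the complement of the poles and the boundary in $M_\delta$ with $\A$, so that the outer half of each collar becomes $\{y\geq1\}$ or $\{y\leq-1\}$ and $f_\delta$ is a rotation there. By the Oxtoby--Ulam theorem, applied to the remaining annulus, we can arrange that $f_\delta$ preserves $\omega$. By theorem \ref{T:BCL} all rotation numbers of a lift of $f_\delta$ coincide, so it rotates the outer half collars by the angle $\alpha$ of $f$. Thus $f_\delta$ is normalized, with flat ends at the boundary circles and polar ends at the poles.

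The surface $M_\delta$ is recovered from $\A$ by adding a circle at each flat end and a point at each polar end. Elements of $\cD$ extend to $M_\delta$. Convergence on bands implies uniform convergence on $M_\delta$, because near a pole a homeomorphism is controlled by the image of a small circle around it. By theorem \ref{T:cylinder}, $f_\delta$ is therefore a uniform limit of conjugates of $R_\alpha$.

Finally, choose homeomorphisms $M_\delta\to M$ that differ by $O(\delta)$ from the retraction collapsing the collars. They conjugate $f_\delta$ to maps of $M$ that converge uniformly to $f$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of corollary \ref{C:main}]
For the first statement, replace $\alpha$ in $h_kR_\alpha h_k^{-1}$ by a sufficiently close rational. The second follows from theorem \ref{T:main} and the opposite approximation, proved in \cite{BCLP,BCL}.
\end{proof}

\section{The displacement estimate}\label{S:estimate}

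We need two lemmas on injective maps.

\begin{lemma}\label{L:koebe}
There is a universal constant $C_0$ with the following property. If $u$ is holomorphic and injective on $\{|t|<1/4\}$, and its image does not contain $D(u(s_0,0),r)$, then $|u(s,0)-u(s_0,0)|<C_0r$ for $|s-s_0|\leq2$.
\end{lemma}
\begin{proof}
Koebe's one-quarter theorem gives $|u'(s_0,0)|\leq16r$. Bieberbach's inequality gives $|u''/u'|\leq16$ on the real axis. See \cite[\S1.3]{Po} for both. Now integrate.
\end{proof}

\begin{lemma}\label{L:length}
Let $J$ be a compact interval, and let $w:[-1,1]\times J\to\C$ be smooth and injective. Suppose that $|w_t|^2\leq K(t)\Jac w$, where $K>0$ and $\int_JK\leq1$. Put $C_1=e^{4\pi}$. For $z\in\C$ and $r>0$, let $E$ be the set of $s\in[-1,1]$ for which $w(\{s\}\times J)$ meets both $D(z,r)$ and the complement of $D(z,C_1r)$. Then $|E|\leq1/2$.
\end{lemma}
\begin{proof}
Let $m(z')=1/|z'-z|$ for $r\leq|z'-z|\leq C_1r$, and $m=0$ elsewhere. For $s\in E$, the Cauchy--Schwarz inequality gives
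\[
 (4\pi)^2\leq\Big(\int_Jm(w)|w_t|\,dt\Big)^2\leq\int_Jm(w)^2\Jac w\,dt .
\]
Integrating over $E$ and using injectivity, we get $16\pi^2|E|\leq\int_\C m^2=8\pi^2$.
\end{proof}

\begin{proof}[Proof of proposition \ref{P:estimate}]
We may assume $\epsilon<1$. Let $B'$ be a band containing the $1$-neighborhoods of $B$ and $f(B)$. Choose $r'>0$ with $C_1r'<\epsilon/2$. Then choose $r>0$ with $C_1C_0r<\epsilon/2$, so small that
\[
 f(D(z,C_1C_0r))\subset D(f(z),r'/2)\qquad\text{for all }z\in B .
\]
Take $j_0$ and $\eta$ from lemma \ref{L:returns} for $B'$ and $r$, and increase $j_0$ so that $|\psi_j-f|<r'/2$ on $B'$ for $j\geq j_0$. Let $\psi=\psi_j$ and $\beta$ be as in the proposition.

On the strip $\{|t|<1/4\}$, every $u\in\cM$ is holomorphic and equals $w$, so it is injective. By lemma \ref{L:returns} and the one-sided return property, the image of this strip contains no disk of radius $r$ centered in $B'$. The same applies to the solution $u(s,t+1)$. Lemma \ref{L:koebe} therefore gives, for $n=0,1$,
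\begin{equation}\label{E:koebe}
 u(s_0,n)\in B',\ \ |s-s_0|\leq2\quad\Longrightarrow\quad|u(s,n)-u(s_0,n)|<C_0r .
\end{equation}

Now let $z\in B$ and $u=u_z$. By \eqref{E:koebe} we have $w(s,0)\in D(z,C_0r)$ for $|s|\leq1$. By \eqref{E:w}, lemma \ref{L:length} applies to $w$ with $J=[0,\frac12]$, where $K=K_0$ on $[\frac12-\tau,\frac12]$ and $K=1$ elsewhere. So for $s\in[-1,1]$ outside a set of measure at most $1/2$ we have $w(s,\frac12)\in D(z,C_1C_0r)$, and hence
\[
 u(s,\tfrac12)=\psi(w(s,\tfrac12))\in D(f(z),r').
\]
For $\frac12\leq t\leq1$ the map $u=\psi\circ w$ is holomorphic and injective. Applying lemma \ref{L:length} to it, with $K=1$, we find $s_0\in[-1,1]$ such that $u(s_0,1)\in D(f(z),C_1r')\subset B'$. By \eqref{E:koebe} again,
\[
 |g_{\psi,\beta}(z)-f(z)|=|u(0,1)-f(z)|<C_0r+C_1r'<\epsilon .\qedhere
\]
\end{proof}

\section{Compactness}\label{S:compactness}

In this section we prove proposition \ref{P:limit}. The map $\psi$ and the field $X$ are fixed, $\beta$ is irrational, and $\lambda_\pm=\rho_\pm-\beta$. We write $\cM_k$, $u_{k,z}$, $g_k$, $\sigma_k$ and $c_k$ for the objects that theorem \ref{T:foliation} associates to $\beta_k$.

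Let $\cL_\beta\subset\cH$ be the set of locally uniform limits of sequences $h_jR_{b_j}h_j^{-1}$ with $h_j\in\cH$ and $b_j\to\beta$. It is closed in $\cH$ and invariant under conjugation. We use the following lemma, which is proved in appendix \ref{A:converse} and holds for every real $\beta$.

\begin{lemma}\label{L:limitrot}
Let $g\in\cL_\beta$.
\begin{enumerate}
\item Every essential simple closed curve in $\A$ meets its image under $g$.
\item If $g^{n_j}(z)-l_j\to z$ for integers $l_j$ and $n_j\to+\infty$, then $l_j/n_j\to\beta$.
\end{enumerate}
\end{lemma}

\subsection{The limiting foliation}

\begin{lemma}\label{L:gradient}
The gradients of the elements of $\bigcup_k\cM_k$ are uniformly bounded.
\end{lemma}
\begin{proof}
Let $N_k<\infty$ be the supremum of $|\nabla u|$ over $\cM_k$, and suppose that $N_k\to\infty$ along a subsequence. Choose $u_k\in\cM_k$ and $\zeta_k=s_k+it_k$, with $t_k\in[0,1]$, such that $|\nabla u_k(\zeta_k)|\geq N_k/2$. The maps $v_k(\zeta)=u_k(\zeta_k+\zeta/N_k)-u_k(\zeta_k)$ have gradient at most $1$, and $(\partial_s+i\partial_t)v_k\to0$ in $C^1$. By elliptic estimates a subsequence converges in $C^1_\loc$ to a nonconstant entire function with bounded derivative, that is, to $\kappa\zeta$ with $\kappa\neq0$.

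For $|t|\leq2$ the difference $w_k-u_k$ is bounded independently of $k$. So by a degree argument the sets $w_k(\R\times(t_k-\frac12,t_k+\frac12))$ contain disks whose radii tend to infinity. As $\psi-\id$ is bounded, a large disk contains two points $z$ and $\psi(z)-l$ with $l=\lfloor\beta\rfloor-1$. For large $k$ we have $l<\beta_k$, which contradicts the one-sided return property.
\end{proof}

Elliptic estimates now bound all higher derivatives as well. We will use the following form of Hurwitz's theorem.
\begin{itemize}
\item[(H)] Suppose that the smooth maps $v_k:\R^2\to\C$ vanish nowhere, satisfy $|(\partial_s+i\partial_t)v_k|\leq C|v_k|$, and converge locally uniformly to $v$. Then $v$ vanishes nowhere or identically.
\end{itemize}
Indeed, on any disk the Cauchy transform writes $v_k=e^{a_k}F_k$, with $F_k$ holomorphic and $a_k$ bounded in a H\"older norm, and the classical theorem applies to $F_k$. The differential inequality holds for the difference of two solutions of the Floer equation, and for $u_s$.

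If $u_k,u_k'\in\cM_k$ converge and the limits agree at $(0,0)$, then the limits coincide by (H). Hence the maps $z\mapsto u_{k,z}$, with values in $C^\infty_\loc$, are locally equicontinuous. After passing to a subsequence they converge locally uniformly to a family of solutions $u_z$ of the first equation in \eqref{E:floer}. By (H), $u_z-u_{z'}$ vanishes nowhere for $z\neq z'$. Put
\[
 g(z)=u_z(0,1),\qquad\sigma^s(z)=u_z(s,0),\qquad V(z)=\partial_su_z(0,0).
\]
The identity $u_{\sigma^ag^n(z)}(s,t)=u_z(s+a,t+n)$ passes to the limit. So $g$ is a homeomorphism in $\cL_\beta$, and it commutes with the flow $\sigma$, whose velocity $V$ is continuous. The maps $g_k$, the flows $\sigma_k$ and their velocities converge locally uniformly to $g$, $\sigma$ and $V$.

\begin{lemma}\label{L:ends}
As $y\to\pm\infty$ we have $g(z)-z\to\beta$ and $V(z)\to i\lambda_\pm$.
\end{lemma}
\begin{proof}
Let $\im z_j\to\pm\infty$. A subsequence of $u_{z_j}-z_j$ converges to a solution with bounded gradient of the equation with $X=r_\pm(t)$. By Liouville's theorem this limit is $\int_0^tr_\pm+\kappa\zeta$ for some $\kappa\in\C$. If $z_j'\to z'$, then in the same way any limit of $u_{z_j+z_j'}-z_j$ has the form $z'+\int_0^tr_\pm+\kappa'\zeta$, and (H) forces $\kappa'=\kappa$. So $g(z_j+\cdot)-z_j$ converges locally uniformly to the translation by $b=\rho_\pm+i\kappa$, which therefore lies in $\cL_\beta$. The first part of lemma \ref{L:limitrot} shows that $b$ is real, and the second that $b=\beta$. Hence $V(z_j)\to\kappa=i\lambda_\pm$.
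\end{proof}

\begin{lemma}\label{L:cross}
The field $V$ has no zeros, and every orbit of $\sigma$ runs from the lower end to the upper end.
\end{lemma}
\begin{proof}
If $V(z)=0$ then $\partial_su_z\equiv0$ by (H). So $u_z(0,\cdot)$ is a trajectory of $X$, $g(z)=\psi(z)$, and $V(g(z))=0$. Thus the zero set of $V$ in $\A$ is a $g$-invariant set on which $g=\psi$, and it is compact by lemma \ref{L:ends}. If it is not empty it contains a recurrent point. The returns of this point satisfy $\liminf l_j/n_j\geq\rho(\psi)>\beta$, contradicting lemma \ref{L:limitrot}.

Near both ends $V$ points upwards. By the Poincar\'e--Bendixson theorem it remains to exclude a closed orbit $\Gamma\subset\A$, say of period $P$. It is essential because $V$ has no zeros. The orbit $g(\Gamma)$ meets $\Gamma$ by lemma \ref{L:limitrot}, so $g(\Gamma)=\Gamma$. For $z\in\Gamma$ and $u=u_z$, the map $w$ descends to $\R/P\Z\times[0,1]\to\A$, with boundary curves $\Gamma$ and $\psi^{-1}(\Gamma)$.

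Let $\Omega$ be the area form preserved by $\psi$. The parts of $\A$ below these two curves have the same finite $\Omega$-area, so $\int w^*\Omega=0$ by Stokes' theorem. But $w^*\Omega$ is a positive multiple of $|u_s|^2ds\wedge dt$ by \eqref{E:w}, and $u_s(0,0)\neq0$. This is a contradiction.
\end{proof}

\subsection{Linearizing the limit}

\begin{proof}[Proof of proposition \ref{P:limit}]
We approximate $g$ uniformly by elements of $\cC_\beta$. Let $\epsilon>0$ be small. The constants in $O(\epsilon)$ will depend only on $\lambda_\pm$. By lemma \ref{L:ends} choose $Y>1$ so that
\begin{equation}\label{E:far}
 |g(z)-z-\beta|<\epsilon,\qquad|V(z)-i\lambda_\pm|<\epsilon\qquad\text{for }\pm y\geq Y-1 .
\end{equation}

\textbf{Step 1: a skew product.} By lemma \ref{L:cross} each orbit of $\sigma$ crosses each of the lines $y=\pm Y$ exactly once, and transversally. So $H(x,s)=\sigma^s(x-iY)$ is a homeomorphism $\R^2\to\C$, and $S=H^{-1}gH$ has the form
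\[
 S(x,s)=(G(x),s+\varphi(x)).
\]
Here $G$ is the lift of an orientation preserving circle homeomorphism, and $\varphi$ is continuous and $1$-periodic. From \eqref{E:far} we get $G(x)=x+\beta+O(\epsilon)$ and $\varphi=O(\epsilon)$.

For large $k$ the line $y=-Y$ is also a global section of $\sigma_k$, and $g_k$ induces maps $G_k\to G$ on it. The map $x\mapsto\re c_k(x-iY)$ conjugates $G_k$ to $R_{\beta_k}$. So $G$ has rotation number $\beta$, and in particular is uniquely ergodic.

For any lift $F$ of a circle homeomorphism put $\varphi_{N,F}=\frac1N\sum_{j<N}\varphi\circ F^j$. There is a continuous periodic function $\chi_{N,F}$ with
\[
 \varphi-\varphi_{N,F}=\chi_{N,F}\circ F-\chi_{N,F} .
\]
By unique ergodicity $\varphi_{N,G}$ converges uniformly to a constant. If this constant were nonzero, then for large $N$ the graph of $\chi_{N,G}$ would be disjoint from its image under $S$, contradicting lemma \ref{L:limitrot}. So $\varphi_{N,G}\to0$.

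Choose $N$ large, and then use lemma \ref{L:circle} to choose $F=\xi R_\beta\xi^{-1}$ very close to $G$. Then $\varphi_{N,F}$ is small, so
\[
 S'(x,s)=\big(F(x),\,s+\varphi(x)-\varphi_{N,F}(x)\big)
\]
is as close to $S$ as we wish, uniformly on $\R^2$. Moreover $S'=\Xi R_\beta\Xi^{-1}$, where $\Xi(x+iy)=(\xi(x),\,y+\chi_{N,F}(\xi(x)))$.

\textbf{Step 2: straightening the orbits near the ends.} Let $T(x)>0$ be the time at which $H(x,\cdot)$ reaches $y=Y$. Define
\[
 \bar H(x,s)=\begin{cases}x-iY+i\lambda_-s&\text{for }s\leq0,\\ H(x,s)&\text{for }0\leq s\leq T(x),\\ H(x,T(x))+i\lambda_+(s-T(x))&\text{for }s\geq T(x).\end{cases}
\]
This is a uniformly continuous homeomorphism $\R^2\to\C$. We claim that $\bar g=\bar HS\bar H^{-1}$ satisfies $\bar g-g=O(\epsilon)$.

If $z$ and $g(z)$ both lie in $\{|y|\leq Y\}$, then $\bar g(z)=g(z)$. Otherwise $|\im z|\geq Y-\epsilon$ by \eqref{E:far}. At the lower end we then have $z=\bar H(x,s)$ with $s\leq O(\epsilon)$. In this range $\bar H(x,s)=x-iY+i\lambda_-s+O(\epsilon)$, so the bounds on $G$ and $\varphi$ give $\bar g(z)=z+\beta+O(\epsilon)$. The upper end is treated in the same way, with $y=Y$ as the section. With \eqref{E:far} this proves the claim.

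Put $h=\bar H\Xi\in\cH$. If $S'$ is close enough to $S$, the uniform continuity of $\bar H$ gives
\begin{equation}\label{E:close}
 hR_\beta h^{-1}=\bar HS'\bar H^{-1}=g+O(\epsilon)\qquad\text{on }\C .
\end{equation}

\textbf{Step 3: making the conjugacy trivial near the ends.} Precomposing $h$ with a change of the variable $y$ does not affect \eqref{E:close}. So we may assume that near each end $h(x+iy)=e(x)+iy$, where $e:\R\to\C$ satisfies $e(x+1)=e(x)+1$ and $\re e$ is an increasing homeomorphism. By \eqref{E:far} and \eqref{E:close},
\[
 e(x+\beta)-e(x)-\beta=O(\epsilon).
\]
Far out in this end, replace $h$ by
\[
 \chi_2(y)\re e(x)+(1-\chi_2(y))x+i\big(y+\chi_1(y)\im e(x)\big).
\]
Here $\chi_1$ and $\chi_2$ decrease from $1$ to $0$ as $|y|$ grows, $\chi_2=1$ wherever $\chi_1\neq0$, and $|\chi_1'|\sup|\im e|<1$. Where $\chi_2=1$ the new map takes vertical lines monotonically to vertical lines, and where $\chi_1=0$ it does the same for horizontal lines. So it is a homeomorphism. It still satisfies $h(z+\beta)-h(z)-\beta=O(\epsilon)$ in the modified region, so \eqref{E:close} persists.

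Now $h$ is the identity near both ends. Replacing it by a uniformly close element of $\cD$ completes the proof.
\end{proof}

\section{Construction of the foliations}\label{S:construction}

We prove theorem \ref{T:foliation}. Here $\beta=p/q$ is rational again. Let $Z=\R\times\R/q\Z$, which is conformally equivalent to $\C\setminus\{0\}$.

\subsection{Existence}
The function $k(\zeta)=\frac1{2q}\coth(\pi\zeta/q)$ is a fundamental solution of $\partial_s+i\partial_t$ on $Z$. It tends exponentially fast to $\pm\frac1{2q}$ as $s\to\pm\infty$. For $b\in L^\infty(Z)$ put
\[
 \cK b(\zeta)=\int_Z\big(k(\zeta-\zeta')-k(-\zeta')\big)\,b(\zeta')\,ds'dt' .
\]
The integral converges absolutely, $\cK b(0)=0$, and $(\partial_s+i\partial_t)\cK b=b$. Moreover
\[
 |\cK b(\zeta_1)-\cK b(\zeta_2)|\leq C(q)\|b\|_\infty|\zeta_1-\zeta_2|^{1/2}\qquad\text{for }|\zeta_1-\zeta_2|\leq1 .
\]
If $b$ has compact support then $\cK b$ is bounded.

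Fix $z\in\C$. Consider the continuous maps $v:Z\to\C$ with $v(0)=0$ that satisfy this H\"older estimate with constant $C(q)\|X-\beta\|_\infty$. They form a compact convex set for the topology of locally uniform convergence. The map
\[
 v\mapsto\cK\big[\,i\,(X(t,z+\beta t+v)-\beta)\big]
\]
takes this set into itself, and is continuous by dominated convergence. By the Schauder--Tychonoff theorem it has a fixed point $v$. Then $u=z+\beta t+v$ solves \eqref{E:floer}, and $u(0,0)=z$. Elliptic estimates on unit disks show that $u$ is smooth and that $|\nabla u|\leq C$, with $C$ independent of $z$.

\subsection{Asymptotic behavior}
Let $\Omega$ be the area form preserved by $\psi$. It has a primitive $\Lambda$ on $\A$ that equals $A(y)\,dx$ near the ends, with $A$ bounded. The closed form $(\psi^{-q})^*\Lambda-\Lambda$ vanishes near the ends, so it is the differential of a bounded function on $\A$.

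Let $u\in\cM$, and apply Stokes' theorem to $w^*\Omega$ on $[s_1,s_2]\times[0,q]$. The sides $s=s_1$ and $s=s_2$ contribute bounded amounts, since $w_t$ is bounded. The other two sides together contribute a bounded amount, since $w(s,q)=\psi^{-q}(w(s,0))$ in $\A$. So by \eqref{E:w},
\[
 \int_{\R\times[0,q]}\mu(t,u)\,|u_s|^2\,ds\,dt<\infty
\]
for a positive continuous function $\mu$ on $[0,q]\times\A$.

Suppose that $u(s_j,0)$ stays in a compact subset of $\A$ for some sequence $|s_j|\to\infty$. Then, modulo $\Z$, a subsequence of $u(s_j+\cdot,\cdot)$ converges to a solution that is independent of $s$. This gives a point $z$ with $\psi^q(z)=z+p$, contradicting $p/q<\rho(\psi)$. As $\nabla u$ is bounded, it follows that each of the two ends of $Z$ is mapped into one of the regions $\{\pm y\geq Y_0\}$.

In the region $\{\pm y\geq Y_0\}$ the equation has the explicit solution
\[
 \ell_\pm(s,t)=\int_0^t(r_\pm-\rho_\pm)+\beta t+i\lambda_\pm s .
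\]
On an end of $Z$ mapped into that region, $u-\ell_\pm$ is holomorphic, $q$-periodic in $t$, and has bounded derivative. So it converges to a constant, and its derivative converges to $0$. Since $\lambda_+$ and $\lambda_-$ are both positive, we conclude that $\im u\to\pm\infty$ as $s\to\pm\infty$, and that
\begin{equation}\label{E:asymp}
 u-\ell_\pm\to c_\pm(u)\in\C,\qquad u_s\to i\lambda_\pm\qquad\text{as }s\to\pm\infty .
\end{equation}

\subsection{Uniqueness}
We use the similarity principle of Carleman, Bers and Vekua. Let $v$ be either $u-u'$ or $u_s$, where $u,u'\in\cM$. By \eqref{E:asymp}, $v$ is a bounded function on $Z$. It satisfies $v_s+iv_t=bv$, where $b$ is bounded, and has compact support because $X$ is independent of $z$ near each end. So $ve^{-\cK b}$ is a bounded holomorphic function on $Z$, hence constant. Therefore $v$ either vanishes identically or is bounded away from $0$.

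It follows that $u_s$ vanishes nowhere, and that distinct elements of $\cM$ agree at no point and have different values of $c_-$. In particular $u_z$ is unique, and is the solution constructed above. Continuity in $z$ follows from uniqueness and the uniform gradient bound $C$. This proves the foliation property.

\subsection{Linearization}
Put $c(z)=c_-(u_z)$. This map is injective, and uniqueness gives
\[
 c(z+1)=c(z)+1,\qquad c(g(z))=c(z)+\beta,\qquad c(\sigma^s(z))=c(z)+i\lambda_-s .
\]
To see that it is continuous, let $m_z(s)$ be the mean of $u_z(s,\cdot)-\ell_-(s,\cdot)$ over $[0,q]$. It is constant in $s$ as long as $u_z(s,\cdot)$ lies in $\{y\leq-Y_0\}$, and the mean of $\im u_z(s,\cdot)$ is $\im m_z(s)+\lambda_-s$. Suppose the latter mean is less than $-Y_0-Cq$ at $s=s_0$. Then it remains so for all $s\leq s_0$, and $c(z)=m_z(s_0)$. This condition is open in $z$, and for every $z$ it holds for some $s_0$. So $c$ is continuous.

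By the first identity $\re c$ takes all real values, so by the third $c$ is onto. By invariance of domain $c$ is a homeomorphism. It commutes with $z\mapsto z+1$ and preserves each end of $\A$, so $c\in\cH$.

\subsection{One-sided returns}
For each $t$ the map $z\mapsto u_z(0,t)$ is continuous, injective and at bounded distance from the identity. So it is a homeomorphism of $\C$. Define a continuous function $\Theta$ on $\R\times\C$ by $\Theta(t,u_z(0,t))=\re c(z)$. Then
\begin{equation}\label{E:theta}
 \Theta(t,z+1)=\Theta(t,z)+1,\qquad\Theta(t+1,z)=\Theta(t,z)-\beta .
\end{equation}

Fix $u\in\cM$ and let $\theta=\re c_-(u)$. The solutions with this value of $\re c_-$ are the translates of $u$ in $s$, so
\[
 \{\Theta=\theta\}=\{(t,u(s,t))\mid(s,t)\in\R^2\}.
\]
For each $t$ the curve $s\mapsto u(s,t)$ is a smooth properly embedded line with bounded real part, running from the lower end to the upper end. By \eqref{E:theta} we have $\Theta>\theta$ on its right and $\Theta<\theta$ on its left. The velocity of a trajectory of $X$ relative to this moving curve is $X-u_t=-iu_s$, which is nonzero and points to the right. As $\theta$ is arbitrary, $t\mapsto\Theta(t,\phi_t(z))$ is strictly increasing for every $z$.

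If $z=w(s,t)$ then $\Theta(t,\phi_t(z))=\theta$. This determines $t$, and then $s$, so $w$ is injective. Finally suppose that $z=w(s_1,t_1)$ and $\psi^n(z)-l=w(s_2,t_2)$, with $t_1,t_2\in I$ and $n\geq1$. Then $t_2+n>t_1$ and $\phi_{t_2+n}(z)=u(s_2,t_2)+l$. By \eqref{E:theta},
\[
 \theta=\Theta(t_1,\phi_{t_1}(z))<\Theta(t_2+n,\phi_{t_2+n}(z))=\theta+l-n\beta .
\]
This completes the proof of theorem \ref{T:foliation}. \qed

\appendix

\section{Proof of proposition \ref{P:converse}}\label{A:converse}

The argument is Le Calvez's, as presented in \cite{Br}, except that we replace Franks' fixed point theorem by an elementary result of Hopf \cite{Ho}. Call $a>0$ a \emph{chord} of a set $K\subset\C$ if $K\cap(K+a)\neq\emptyset$.

\begin{theorem}[Hopf]
If $K\subset\C$ is compact and connected, then the set of positive numbers that are not chords of $K$ is closed under addition.
\end{theorem}

\begin{proof}[Proof of lemma \ref{L:limitrot}]
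Let $g$ be the limit of $g_k=h_kR_{\beta_k}h_k^{-1}$, where $\beta_k\to\beta$. A rotation preserves $\omega$, so it moves no essential simple closed curve off itself. This property passes to conjugates and to limits, which proves (1).

Suppose that (2) fails. By symmetry we may assume that $l_j/n_j>\beta+2\eta$ for infinitely many $j$, where $\eta>0$. Choose $l/n\in(\beta,\beta+\eta)$ with $n\geq1$ and $g^n(z)\neq z+l$; this excludes at most one rational value. Choose a closed disk $B$ centered at $z$, of diameter less than $1$, with $g^n(B)\cap(B+l)=\emptyset$. Choose an integer $l_0>n(|\beta|+1)$ with $g^r(B)\cap(B+l_0)=\emptyset$ for $0\leq r<n$.

Write $n_j=mn+r$ with $0\leq r<n$. We can fix $j$ so large that $l_1=l_j-ml-l_0\geq0$ and $g^{n_j}(z)-l_j$ lies in the interior of $B$. For large $k$ all these relations also hold for $g_k$. Then the positive numbers $l-n\beta_k$, $l_0-r\beta_k$ and $1$ are not chords of $h_k^{-1}(B)$, whereas
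\[
 l_j-n_j\beta_k=m(l-n\beta_k)+(l_0-r\beta_k)+l_1
\]
is a chord. This contradicts Hopf's theorem.
\end{proof}

\begin{proof}[Proof of proposition \ref{P:converse}]
Remove the poles and the boundary, and choose lifts such that $g_k=h_kR_{\beta_k}h_k^{-1}\to f$ locally uniformly in $\cH$, with $\beta_k\equiv\alpha$ modulo $1$. The arc $h_k^{-1}([0,1])$ has $1$ as a chord. By Hopf's theorem $\beta_k-\lfloor\beta_k\rfloor$ or $\lceil\beta_k\rceil-\beta_k$ is also a chord. So $g_k([0,1])$ meets $[0,1]+l$ for some integer $l$ with $|l-\beta_k|<1$, and the sequence $\beta_k$ is bounded.

Hence $f\in\cL_\beta$ for some $\beta\equiv\alpha$. By lemma \ref{L:limitrot}, $f$ has no periodic point in $\A$ and its angle is $\beta$. On a boundary circle its rotation number is $\alpha$ by continuity, so it has no periodic point there either.
\end{proof}

\section{Adapted coordinates and smoothing}\label{A:top}

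\begin{proof}[Proof of lemma \ref{L:coordinates}]
Take $\gamma$ from theorem \ref{T:BCL} with $m$ large. A thin neighborhood of $\gamma$ still has disjoint iterates, and contains uncountably many disjoint lines parallel to $\gamma$. So we may assume that $\gamma$ has area zero.

Lift $\gamma$ to $\C$. The lines $\gamma_{j,l}=f^j(\gamma)+l$, for $0\leq j\leq m$ and $l\in\Z$, are pairwise disjoint. Let $\alpha'$ be the signed $\omega$-area between $\gamma$ and $f(\gamma)$. Since $f$ preserves $\omega$, the signed area between $\gamma$ and $\gamma_{j,l}$ is $j\alpha'+l$. So the points $j\alpha'\in\R/\Z$, $0\leq j\leq m$, have the same cyclic order as the points $j\alpha$. If $m$ is large, it follows that the gaps in $\{j\alpha'+l\mid0\leq j<m,\ l\in\Z\}$ are smaller than $\eta/3$.

The lines cut the two-point compactification of $\A$ into Jordan domains. Applying the theorems of Schoenflies and Oxtoby--Ulam in each domain, we find an $\omega$-preserving $\Phi\in\cH$ that takes $\gamma_{j,l}$ to the vertical line $x=j\alpha'+l$. A point between two consecutive lines with $j<m$ is mapped by $f$ between their images. Hence $|\re(\Phi f\Phi^{-1}(z)-z)-\alpha'|\leq\eta/3$. Applying this to a recurrent point with rotation number $\alpha$ gives $|\alpha-\alpha'|\leq\eta/3$.
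\end{proof}

\begin{proof}[Proof of lemma \ref{L:smoothing}]
We begin with a remark. Let $F\in\cH$ preserve $\omega$, and let $N$ be a half-cylinder neighborhood of an end of $\A$. Then some $\omega$-preserving homeomorphism of $\A$ supported in $N$ agrees with $F$ near that end. Indeed, restrict $F$ to a much smaller half-cylinder, extend it by the Schoenflies theorem, and correct the measure on the annulus in between by the Oxtoby--Ulam theorem. We lift such a homeomorphism so that it is the identity outside $N$.

Fix $\beta'\in(\beta,\alpha)$. By lemma \ref{L:coordinates} there is an $\omega$-preserving $\Phi$ such that $f_0=\Phi f\Phi^{-1}$ satisfies $\re(f_0(z)-z)>\beta'$. Let $N\subset N'$ be unions of small half-cylinder neighborhoods of the polar ends, with the closure of $N$ inside the interior of $N'$.

By the remark there is an $\omega$-preserving $f_1$ that equals $f_0$ outside $N$ and is an integer translation near each polar end. The function $\re(f_1(z)-z)$ is bounded on $N$. Put $f_2(z)=f_1(z+\chi(y))$, where $\chi\geq0$ is continuous, supported in $N'$, and equal to a large constant on $N$. Then $f_2$ preserves $\omega$, is a rotation near each polar end, and satisfies $\re(f_2(z)-z)>\beta'$ everywhere.

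By the remark again there is an $\omega$-preserving $\Psi$, supported in $\Phi^{-1}(N')$, that agrees with $\Phi$ on $\A$ near the polar ends. Put
\[
 f_3=\Psi\Phi^{-1}f_2\,\Phi\Psi^{-1}.
\]
If $N'$ is small enough, $f_3$ equals $f$ on any given band. It preserves $\omega$, and near each end it is a rotation through an angle greater than $\beta'$. On the invariant compact annulus in between, its conjugacy with $f_2$ is at bounded distance from the identity. Hence for some $n$,
\[
 \inf_z\re(f_3^n(z)-z)>n\beta .
\]

After composition with a smooth twist, $f_3$ is the identity near both ends. So it is a uniform limit of $\omega$-preserving maps $\psi\in\cD$ that agree with $f_3$ near the ends. The last inequality persists for $\psi$ close to $f_3$, and gives $\rho(\psi)>\beta$.
\end{proof}

\end{document}
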